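# Convergence of projector-splitting and DMRG sweeps to the ground state

Claude

*Autonomous unpublished manuscript*

**Abstract.** In imaginary time, the projector-splitting integrator for tensor trains computes the lowest eigenvector of a Hamiltonian, and for infinite step size it becomes the two-site DMRG algorithm. We prove that this algorithm, with its usual SVD truncation and without any safeguard, converges in polynomial time for gapped nearest-neighbour chains. This holds for every starting value whose energy is below the second eigenvalue by a fixed margin, and the second eigenvalue is the sharp threshold. The error decreases linearly to the level of the rank-$k$ truncation error of the ground state, at a working rank that exceeds $k$ by a polynomial factor. No constant depends on small singular values. A starting value can be obtained by continuation along a gapped path or, from any tensor train with inverse-polynomial overlap, by the integrator with finite step size.

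## 1 Introduction

Tensor trains, or matrix product states, are the standard format for the lowest eigenvector of a Hermitian operator on a tensor product of many spaces. They are usually computed by White's density matrix renormalization group (DMRG) [21]. This algorithm sweeps through the train, solves a small eigenvalue problem for two neighbouring factors, and restores the rank by a truncated singular value decomposition. We ask when it finds the ground state, after how many sweeps, and at which rank.

The question is closely tied to dynamical low-rank approximation. Lubich and Oseledets [16] introduced the projector-splitting integrator for matrices and showed that it tolerates an overestimated rank. They named optimization and tensor formats as its next applications. The extension to tensor trains was given in [17, 5], and in [5] DMRG was identified as the integrator in imaginary time with infinite step size. The error analysis of projector splitting is now well developed [8, 23, 24]. It concerns small steps on bounded time intervals, however, and does not say whether the sweeps reach the minimizer.

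Less is known about the optimization problem. One-site sweeps converge locally to nondegenerate minimizers of full rank [18], and there is a local theory for projector splitting in matrix fixed-point iterations [10]. Sweeps enriched by the residual converge globally for positive definite linear systems, in an analysis that lets the ranks grow [4]. Iterations with soft thresholding control both error and rank [3]. For gapped chains, ground states can be computed in polynomial time by the algorithms of [13, 2] and, along a gapped path, by that of [7]. These algorithms are all different from DMRG. As far as we know, no bound polynomial in the length $d$ of the chain has been proved for the rank and the number of sweeps that DMRG needs.

Here we prove such a bound. Let $\varepsilon_k$ be the largest error of a best rank-$k$ approximation to a matricization of the ground state $Y_*$. After $s$ sweeps, two-site DMRG with rank $r\ge k\,d^{O(1)}$ satisfies
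$$
1-|\langle Y_*,Y^{(s)}\rangle|^2\le (1-c\,d^{-4})^s+\varepsilon_k^2 ,
$$
provided that $\varepsilon_k$ is small and the initial energy is below the second eigenvalue. The constant $c$ and the exponent depend on the margin by which it is below. Some condition on the starting value is unavoidable, since DMRG can stagnate at the second eigenvalue. Our exponents are far larger than those seen in practice.

The proof rests on two observations. First, the splitting of the tangent-space projector remains an orthogonal projector when the left bases come from the current sweep and the right bases from the previous one. This is the ordering behind the exactness theorem of [16]. It shows that a sweep gains a definite part of the excess energy, however far the bases rotate. Second, truncation cannot undo this gain. Each local solution is itself a gapped ground state, and this forces its discarded part to be small *relative to the current error*.

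Section 2 fixes the setting and Section 3 describes the sweeps. Section 4 contains the convergence results. Section 5 shows by examples that the assumptions on the starting value and on the interaction are needed, and Section 6 lists open questions.

## 2 Low-rank approximation of ground states

We work in $\mathcal H=(\mathbb C^n)^{\otimes d}$ with $n,d\ge2$. The inner product is linear in its second argument. We write $\|\cdot\|$ for the Euclidean norm of tensors and for the operator norm of operators.

*Bond $i$*, for $1\le i\le d-1$, separates the first $i$ modes from the others. The corresponding matricization of $Y$ is $Y^{\langle i\rangle}$, and the ranks of these matrices are the tensor train ranks of $Y$. For a matrix $M$ with singular values $\sigma_1\ge\sigma_2\ge\dots$ we put
$$
\|M\|_*=\sum_j\sigma_j,\qquad \operatorname{tail}_k(M)=\Big(\sum_{j>k}\sigma_j^2\Big)^{1/2}.
$$
Thus $\operatorname{tail}_k(M)$ is the Frobenius distance from $M$ to the matrices of rank at most $k$.

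Let $H$ be Hermitian with eigenvalues $E_0\le E_1\le\dots$, gap $\Delta=E_1-E_0$, and a normalized ground state $Y_*$. The energy of a unit tensor is $E(Y)=\langle Y,HY\rangle$, and
$$
E(Y)-E_0\ge\Delta\,\big(1-|\langle Y_*,Y\rangle|^2\big). \tag{2.1}
$$
Approximability of the ground state is measured by
$$
\varepsilon_k=\max_{1\le i\le d-1}\operatorname{tail}_k\big(Y_*^{\langle i\rangle}\big).
$$

We assume throughout that $\|H\|\le d$ and that, across every bond,
$$
H=H'\otimes I+I\otimes H''+\sum_{\alpha=1}^pB_\alpha\otimes C_\alpha,\qquad \sum_{\alpha=1}^p\|B_\alpha\|\,\|C_\alpha\|\le1, \tag{2.2}
$$
with Hermitian $H',H''$ and $p\ge1$. These norm bounds fix the unit of energy. Note that $\Delta\le2d$.

The main example is a *nearest-neighbour operator* $H=\sum_{j=1}^{d-1}H_j$. Here $H_j$ is Hermitian, acts on modes $j$ and $j+1$, and has the form of the last sum in (2.2), with the same bound. Any chain with two-site terms of norm at most $1$ is of this kind, with $p=n^2$, after division by $n^2$.

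## 3 The integrator

### 3.1 Splitting of the projector, abstract formulation

Let $L_0=R_d=\mathbb C$, and consider nested subspaces
$$
L_i\subset L_{i-1}\otimes\mathbb C^n,\qquad R_i\subset\mathbb C^n\otimes R_{i+1},\qquad 1\le i\le d-1 .
$$
The column spaces and the row spaces of the matricizations of a tensor are nested in this way. We do not assume that the $L_i$ and the $R_i$ belong to the same tensor. Put
$$
\mathcal V_i=L_{i-1}\otimes\mathbb C^n\otimes\mathbb C^n\otimes R_{i+1},\qquad 
\mathcal V_i'=L_i\otimes\mathbb C^n\otimes R_{i+1}.
$$
Then $\mathcal V_i'\subset\mathcal V_i$, and $\mathcal V_i'\subset\mathcal V_{i+1}$ for $i\le d-2$. With the orthogonal projectors $P_i$ and $P_i'$ onto these spaces, define
$$
\Pi=\sum_{i=1}^{d-1}P_i-\sum_{i=1}^{d-2}P_i' .
$$

When all the spaces come from one tensor, $\Pi$ is the two-site projector of [5]. In that case the following lemma is known; see [5, 14].

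**Lemma 3.1.** *The operator $\Pi$ is an orthogonal projector whose range contains every $\mathcal V_i$, and*
$$
\|\Pi G\|^2\le\sum_{i=1}^{d-1}\|P_iG\|^2\qquad\text{for all }G\in\mathcal H. \tag{3.1}
$$
*If $H$ is a nearest-neighbour operator, then for all $Y\in\mathcal H$ and all $Z_i\in\mathcal V_i$,*
$$
\|(I-\Pi)HY\|\le\sum_{i=1}^{d-1}\|Y-Z_i\| . \tag{3.2}
$$

*Proof.* Let $\Lambda_i$ project the first $i$ modes orthogonally onto $L_i$, and let $\Gamma_i$ project the last $d-i$ modes onto $R_i$. By nestedness, $I=\Lambda_0\ge\Lambda_1\ge\dots$ and $\Gamma_1\le\dots\le\Gamma_d=I$. Moreover, $\Gamma_{i+1}$ commutes with $\Lambda_{i-1}$ and $\Lambda_i$. We have $\Pi=\sum_iQ_i$ with
$$
Q_i=(\Lambda_{i-1}-\Lambda_i)\Gamma_{i+1}\quad(i\le d-2),\qquad Q_{d-1}=\Lambda_{d-2}.
$$
The $Q_i$ are orthogonal projectors with mutually orthogonal ranges, and $Q_i\le P_i$. So $\Pi$ is an orthogonal projector and (3.1) holds.

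If $V\in\mathcal V_j$, then $\Lambda_{j-1}V=V$ and $\Gamma_{i+1}V=V$ for $i\ge j$. Telescoping gives $V=\sum_{i\ge j}Q_iV$, which is in the range of $\Pi$.

Finally, $H_i$ maps $\mathcal V_i$ into itself. Hence $(I-\Pi)HY=(I-\Pi)\sum_iH_i(Y-Z_i)$, and (3.2) follows from $\|H_i\|\le1$. ∎

### 3.2 The sweep with finite step size

This is the two-site integrator of [5] for $\dot Y=-HY$. We are given nested spaces $R_i$ of dimension at most $r$ and a unit tensor $Y_0\in\mathbb C^n\otimes R_1$. For $i=1,\dots,d-1$:

1. Compute $Z_i=\exp(-hP_iHP_i)\,Y_{i-1}\in\mathcal V_i$.
2. Let $L_i$ be spanned by $r$ leading left singular vectors of $Z_i^{\langle i\rangle}$, so that $\Lambda_iZ_i$ is the truncated SVD.
3. Set $Y_i=\exp(+hP_i'HP_i')\,\Lambda_iZ_i$ if $i<d-1$, and $Y_{d-1}=\Lambda_{d-1}Z_{d-1}$.

If $Z_i^{\langle i\rangle}$ has rank less than $r$, then $L_i$ may be any subspace of $L_{i-1}\otimes\mathbb C^n$ that has dimension at most $r$ and contains the column space. All our results hold for every such choice.

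The result of the sweep is $Y_{d-1}$, normalized. Its ranks are at most $r$. The next sweep is the mirror image: it uses the spaces $L_i$ and renews the $R_i$. We write $Y^{(s)}$ for the result of $s$ sweeps.

### 3.3 Infinite step size: the DMRG sweep

For $h=\infty$ the first substep becomes an eigenvalue problem and the backward substep is dropped. For $i=1,\dots,d-1$:

1. Compute a unit tensor $Z_i$ that minimizes the energy in $\mathcal V_i$.
2. Choose $L_i$ as before and set $Y_i=\Lambda_iZ_i/\|\Lambda_iZ_i\|$.

This is the finite-system two-site DMRG algorithm [21]. Its eigenvalue problems have dimension at most $n^2r^2$, and for nearest-neighbour operators the cost of a sweep is polynomial in $d$, $n$ and $r$. The truncation in step 2 can raise the energy, so the method is not monotone.

### 3.4 Interactions of longer range

For a general operator (2.2) we use *expanded bases*, in the manner of [4, 22]. Before a left-to-right sweep, $R_i$ is taken to be the sum of the row spaces of $Y_0^{\langle i\rangle}$ and $(HY_0)^{\langle i\rangle}$. These spaces are nested and have dimension at most $(p+2)r$, and both $Y_0$ and $HY_0$ lie in $\mathcal V_1$. The opposite direction is treated symmetrically.

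## 4 Convergence under over-approximation

### 4.1 The DMRG sweep

The following theorem is our main result. Its rank condition makes no reference to the retained singular values of $Y_*$ or of the iterates, and these may be arbitrarily small or zero.

**Theorem 4.1.** *Let $\Delta>0$. Suppose that $H$ is a nearest-neighbour operator, or that expanded bases are used. Let $\gamma$, $k\ge1$ and $\varepsilon$ satisfy*
$$
0<\gamma\le\min(1,\Delta/4),\qquad \varepsilon_k\le\varepsilon\le\tfrac12\sqrt{\gamma/\Delta},
$$
*and assume that*
$$
E(Y^{(0)})\le E_1-2\gamma,\qquad r\ge p\,k\,d^2\Big(\frac{40\,d^2}{\gamma}\Big)^{3+6/\gamma}. \tag{4.1}
$$
*Then, with $\rho=\gamma^2/(64d^4)$, the DMRG iterates satisfy for all $s\ge0$*
$$
E(Y^{(s)})-E_0\le(1-\rho)^s\big(E(Y^{(0)})-E_0\big)+\Delta\varepsilon^2
$$
*and*
$$
1-|\langle Y_*,Y^{(s)}\rangle|^2\le(1-\rho)^s+\varepsilon^2 .
$$

Every starting value with energy below $E_1$ satisfies the first condition in (4.1) for some $\gamma$. If $Y_*$ has ranks at most $k$, we may take $\varepsilon=0$ and obtain linear convergence to the exact ground state.

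The truncation error is controlled by the next lemma. Deducing singular value decay from a filter that damps the excited states is an idea from the area law proofs [6, 1] and from [11]. Growth of the nuclear norm under a bounded coupling is used in [9]. What we need here is a bound proportional to the distance from a low-rank matrix, at a rank that does not depend on this distance.

**Lemma 4.2.** *Let $\widehat H$ be a Hermitian operator of the form (2.2) on a tensor product of two spaces, whose elements we regard as matrices. Suppose that $\|\widehat H\|\le d$ and that the lowest eigenvalue $\lambda$, with unit eigenvector $Z$, is simple and separated from the others by at least $\gamma>0$. Let $X$ have rank at most $k$ and satisfy $\langle Z,X\rangle=1$. If $0<\omega\le1$ and*
$$
r\ge p\,k\,d^2\,(2/\omega)^{2+4/\gamma},
$$
*then $\operatorname{tail}_r(Z)\le\omega\,\|X-Z\|$.*

*Proof.* (a) Put $A=\widehat H-\lambda$, so that $\|A\|\le2d$. We first show that
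$$
\|e^{-tA}M\|_*\le e^{2t}\|M\|_*\qquad(t\ge0). \tag{4.2}
$$
Let $W$ be the last sum in (2.2). Let $b$ be the sum of the lowest eigenvalues of $H'$ and $H''$, and put $A_0=H'\otimes I+I\otimes H''-b$. Then $A=A_0+W-(\lambda-b)$, and $|\lambda-b|\le\|W\|\le1$.

The operator $e^{-tA_0}$ multiplies a matrix by a contraction from each side, so it does not increase the nuclear norm. By (2.2), neither does $W$. The variation-of-constants formula therefore gives
$$
\|e^{-tA}M\|_*\le\|M\|_*+2\int_0^t\|e^{-uA}M\|_*\,du,
$$
and Gronwall's inequality yields (4.2).

(b) Since $AZ=0$, we have for $\beta\ge0$
$$
Z=X-N-e^{-\beta A}(X-Z),\qquad N=\int_0^\beta e^{-tA}AX\,dt . \tag{4.3}
$$
The last term has norm at most $e^{-\gamma\beta}\|X-Z\|$, because $X-Z$ is orthogonal to $Z$.

The matrix $AX$ has rank at most $(p+2)k$ by (2.2). It equals $A(X-Z)$, so its norm is at most $2d\|X-Z\|$. With (4.2) we obtain
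$$
\|N\|_*\le\tfrac12e^{2\beta}\|AX\|_*\le d\,e^{2\beta}\sqrt{(p+2)k}\;\|X-Z\| .
$$
For every matrix $N$ and every $m\ge1$,
$$
\operatorname{tail}_m(N)^2\le\frac1m\Big(\sum_{j\le m}\sigma_j\Big)\Big(\sum_{j>m}\sigma_j\Big)\le\frac{\|N\|_*^2}{4m}.
$$
Approximating $N$ in (4.3) with rank $m=r-k$ gives
$$
\operatorname{tail}_r(Z)\le\Big(e^{-\gamma\beta}+\frac d2\,e^{2\beta}\sqrt{\frac{(p+2)k}{r-k}}\Big)\|X-Z\| .
$$
Choose $\beta=\gamma^{-1}\log(2/\omega)$, so that the first term in the bracket is $\omega/2$. The assumption on $r$ implies $r\ge4k$, and hence
$$
r-k\ge\tfrac34r\ge\tfrac14(p+2)\,k\,d^2(2/\omega)^{2+4/\gamma}.
$$
The second term is therefore also at most $\omega/2$. ∎

*Proof of Theorem 4.1.* Consider a left-to-right sweep from $Y_0$, and assume $x:=E(Y_0)-E_0\le\Delta-2\gamma$. We prove that
$$
E(Y_{d-1})-E_0\le(1-\rho)\,x+\rho\,\Delta\varepsilon^2 . \tag{4.4}
$$
Since $\Delta\varepsilon^2\le\gamma/4\le\Delta-2\gamma$, the right-hand side is again at most $\Delta-2\gamma$. The mirrored sweep is covered by symmetry. Induction then gives the first bound of the theorem, and (2.1) gives the second.

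We use the notation
$$
\lambda_i=E(Z_i),\qquad a_i=E(Y_{i-1})-\lambda_i,\qquad y_i=E(Y_i)-E_0+\Delta\varepsilon^2 .
$$
We have $a_i\ge0$ because $Y_{i-1}\in\mathcal V_i$. Let $\tau_i$ be the sine of the angle between $Z_i$ and $Y_i$, which equals $\operatorname{tail}_r(Z_i^{\langle i\rangle})$. Phases do not affect the algorithm, and we choose them so that $\langle Y_{i-1},Z_i\rangle\ge0$ and $\langle Z_i,Y_i\rangle\ge0$. The distance between two unit vectors with nonnegative inner product is at most $\sqrt2$ times the sine of their angle.

(a) *One local step.* Suppose that $E(Y_{i-1})\le E_1-\gamma$, and let $\widehat H$ be the compression of $H$ to $\mathcal V_i$. Its lowest eigenvalue is $\lambda_i\le E_1-\gamma$. By the min-max principle its second eigenvalue is at least $E_1$, so its gap is at least $\gamma$. Since $Y_{i-1}$ and $Y_i$ lie in $\mathcal V_i$, it follows that
$$
\|Z_i-Y_{i-1}\|^2\le\frac{2a_i}\gamma,\qquad \|Y_i-Z_i\|^2\le2\tau_i^2,\qquad E(Y_i)-\lambda_i\le2d\,\tau_i^2 . \tag{4.5}
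$$

The space $\mathcal V_i$ is a tensor product across bond $i$. Hence $\widehat H$ inherits the form (2.2), and $P_i$ does not increase the rank at that bond. Take $X_*$ of rank at most $k$ at bond $i$ with $\|X_*-Y_*\|\le\varepsilon$, and put $c=\langle Z_i,X_*\rangle$. By (2.1),
$$
|c|\ge\sqrt{\gamma/\Delta}-\varepsilon\ge\tfrac12\sqrt{\gamma/\Delta},\qquad 
\|X_*-cZ_i\|\le\sqrt{(\lambda_i-E_0)/\Delta}+\varepsilon .
$$
The second inequality holds because its left-hand side is the distance from $X_*$ to the line through $Z_i$.

The tensor $X=P_iX_*/c$ has rank at most $k$ at bond $i$ and satisfies $\langle Z_i,X\rangle=1$. Moreover,
$$
\|X-Z_i\|^2\le\frac{\|X_*-cZ_i\|^2}{|c|^2}\le\frac8\gamma\big(\lambda_i-E_0+\Delta\varepsilon^2\big)\le\frac8\gamma\,y_{i-1}.
$$
We apply Lemma 4.2 with $\omega^2=\gamma\rho/(192d^2)$. This is allowed by (4.1), since
$$
(2/\omega)^2=49152\,d^6/\gamma^3\le(40d^2/\gamma)^3 .
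$$
The lemma gives
$$
\operatorname{tail}_r\big(Z_i^{\langle i\rangle}\big)^2\le\frac{\rho}{24d^2}\,y_{i-1}. \tag{4.6}
$$
Below we use only the weaker bound
$$
\tau_i^2\le\frac{\rho}{6d^2}\,y_{i-1}. \tag{4.7}
$$

(b) *The energy stays below $E_1-\gamma$.* As long as (a) applies, (4.5) and (4.7) give $y_i\le(1+\rho/(3d))\,y_{i-1}$. Therefore
$$
y_i\le e^{\rho/3}y_0\le(1+\rho)\,y_0 .
$$
Since $y_0\le\Delta\le2d$, we have $\rho y_0\le\gamma$, and so $E(Y_i)\le E(Y_0)+\gamma\le E_1-\gamma$. By induction, (a) applies to every step of the sweep. Summing (4.7) yields
$$
\sum_i\tau_i^2\le\frac\rho{3d}\,y_0 . \tag{4.8}
$$

(c) *The gain of a sweep.* Let $G=(H-E(Y_0))Y_0$. The operator $(H-E_0)(H-E_1)$ is positive semidefinite, which gives Temple's inequality
$$
\|G\|^2\ge\big(E(Y_0)-E_0\big)\big(E_1-E(Y_0)\big)\ge2\gamma x . \tag{4.9}
$$

We bound $G$ from above in terms of $\mu=\max_i\|Z_i-Y_0\|$. To this end we apply Lemma 3.1 with the old spaces $R_i$ and the new spaces $L_i$. The resulting $\mathcal V_i$ are exactly the spaces used in the sweep.

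From $P_i(H-\lambda_i)Z_i=0$ we get
$$
P_iG=P_i(H-\lambda_i)(Y_0-Z_i)+\big(\lambda_i-E(Y_0)\big)P_iY_0 .
$$
Each of the two terms has norm at most $2d\mu$. By (3.1), $\|\Pi G\|^2\le16d^2(d-1)\mu^2$.

Since $Y_0\in\mathcal V_1$, we have $(I-\Pi)G=(I-\Pi)HY_0$. For a nearest-neighbour operator, (3.2) bounds its norm by $(d-1)\mu$. With expanded bases it is zero. In both cases
$$
\|G\|^2\le16\,d^3\mu^2 . \tag{4.10}
$$
By (4.5) and the triangle and Cauchy–Schwarz inequalities,
$$
\mu^2\le4d\sum_i\Big(\frac{a_i}\gamma+\tau_i^2\Big).
$$
Together with (4.9) and (4.10), this gives
$$
\sum_ia_i\ge2\rho\,x-\gamma\sum_i\tau_i^2 .
$$

(d) *The balance.* We add the energy changes of all substeps and use (4.5), $\gamma\le d$ and (4.8):
$$
E(Y_{d-1})-E_0\le x-\sum_ia_i+2d\sum_i\tau_i^2\le(1-2\rho)\,x+\rho\,y_0 .
$$
Since $y_0=x+\Delta\varepsilon^2$, this is (4.4). ∎

The local eigenvalue problems need not be solved exactly. Suppose that the algorithm truncates a unit tensor in $\mathcal V_i$ at distance at most $\zeta$ from $Z_i$. Then $\tau_i\le\operatorname{tail}_r(Z_i^{\langle i\rangle})+2\zeta$. Since $y_{i-1}\ge4\gamma\varepsilon^2$, the bound (4.6) still implies (4.7) if $\zeta\le\gamma^{3/2}\varepsilon/(40d^3)$. The rest of the proof is unchanged.

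### 4.2 The sweep with finite step size

With small steps, the condition on the initial energy can be replaced by a much weaker condition on the overlap, and no gap is needed. The estimate of the overlap lost in a truncation follows the trimming argument of [13].

**Theorem 4.3.** *Let $H$ be a nearest-neighbour operator and let $0<\eta,c_0\le1$. Assume that $|\langle Y_*,Y^{(0)}\rangle|\ge c_0$ and*
$$
h\le\frac{c_0\eta}{200\,d^4},\qquad \varepsilon_k\le\frac{c_0\eta}{16\,d^2},\qquad r\ge k\Big(\frac{16\,d}{c_0\eta h}\Big)^2 .
$$
*Then the method of Section 3.2 yields $E(Y^{(s)})\le E_0+\eta$ for some $s\le 4(\eta h)^{-1}\log(1/c_0)$.*

*Proof.* Consider a sweep from a unit tensor $Y_0$ with $E(Y_0)>E_0+\eta$ and $c=|\langle Y_*,Y_0\rangle|\ge c_0$. Let $T_i=Z_i-\Lambda_iZ_i$ be the discarded parts.

(a) All tensors occurring in the sweep, including those along the exponential flows, have norm at most $e^{2hd^2}\le\frac43$. Each flow therefore moves the tensor by at most $\frac43hd$. The rank of $Y_{i-1}$ at bond $i$ is at most $\dim R_i\le r$, so that also
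$$
\|T_i\|\le\|Z_i-Y_{i-1}\|\le\tfrac43hd .
$$
Consequently all these tensors are within $\mu=4hd^2$ of $Y_0$.

The increments of the flows differ from $-hP_iHY_0$ and $+hP_i'HY_0$, respectively, by at most $hd\mu$ each. These leading terms add up to $-h\Pi HY_0$. By (3.2), $\|(I-\Pi)HY_0\|\le d\mu$. Hence
$$
Y_{d-1}=Y_0-hHY_0-\sum_iT_i+D,\qquad \|D\|\le2hd^2\mu+hd\mu\le10h^2d^4 . \tag{4.11}
$$

(b) Since $\langle Z_i,T_i\rangle\ge0$, we have $-\operatorname{Re}\langle Y_0,T_i\rangle\le\mu\|T_i\|$. With $\sqrt{1+u}\le1+u/2$ and (4.11), we obtain
$$
\begin{aligned}
\|Y_{d-1}\|&\le1+\operatorname{Re}\langle Y_0,Y_{d-1}-Y_0\rangle+\tfrac12\mu^2\\
&\le1-hE(Y_0)+24h^2d^4\le1-hE_0-\tfrac78\eta h .
\end{aligned}
$$

(c) The largest singular value of $T_i^{\langle i\rangle}$ is at most $\frac43r^{-1/2}$. The rank-$k$ truncation of $Y_*^{\langle i\rangle}$ has nuclear norm at most $\sqrt k$. Therefore
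$$
|\langle Y_*,T_i\rangle|\le\tfrac43\sqrt{k/r}+\tfrac43hd\,\varepsilon_k\le\frac{c_0\eta h}{6d}.
$$
Since $\|D\|\le c_0\eta h/20$, it follows from (4.11) that
$$
|\langle Y_*,Y_{d-1}\rangle|\ge c\,\big(1-hE_0-\tfrac14\eta h\big).
$$

We divide this by the bound in (b), which lies in $(0,\frac54]$. After normalization, the overlap has grown by a factor of at least $1+\eta h/2\ge e^{\eta h/4}$. This repeats as long as the energy exceeds $E_0+\eta$. The overlap cannot exceed $1$, which gives the bound on $s$. ∎

### 4.3 Polynomial complexity

We use the one-dimensional area law [6, 1] in the following form. For given $n$ and $\Delta_0>0$ there are constants $C,\kappa>0$ such that every nearest-neighbour operator with gap at least $\Delta_0$ satisfies
$$
\varepsilon_k\le Ck^{-\kappa}\qquad\text{for all }k\text{ and }d. \tag{4.12}
$$

**Corollary 4.4.** *Fix $n$ and $\Delta_0>0$. Let $H$ be a nearest-neighbour operator with gap at least $\Delta_0$, and let $0<\vartheta\le\frac12$. In each of the following cases a tensor train $Y$ with $1-|\langle Y_*,Y\rangle|^2\le\vartheta$ is obtained for every rank $r$ above a bound that is polynomial in $d$ and $1/\vartheta$, and in case 3 also in $1/c_0$. The starting value is assumed to have ranks at most $r$.*

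1. *If the starting value has energy at most $E_0+\Delta_0/2$, then $O(d^4\log(1/\vartheta))$ DMRG sweeps suffice.*
2. *Let $H(t)$, $0\le t\le1$, be nearest-neighbour operators with gaps at least $\Delta_0$ and $\|H(t)-H(t')\|\le Kd\,|t-t'|$ for a fixed $K$. Suppose that $H(1)=H$ and that $H(0)$ has a known ground state of rank one. Then $O(d^5+d^4\log(1/\vartheta))$ DMRG sweeps along this path suffice.*
3. *If the starting value has overlap at least $c_0$ with $Y_*$, then $O(d^4c_0^{-1}\log(1/c_0))$ sweeps with finite step size, followed by the sweeps of case 1, suffice.*

*Proof.* Put $\gamma=\min(1,\Delta_0/4)$ and $\varepsilon^2=\min(\gamma/(8d),\vartheta/2)$. By (4.12), $\varepsilon_k\le\varepsilon$ for some $k$ polynomial in $d$ and $1/\vartheta$. We can take $p\le n^2$ or, for a given representation of the $H_j$, regroup its terms so that $p$ is bounded in terms of $n$; indeed Lemma 4.2 uses $p$ only to bound the rank of $WX$, which is at most $n^2k$. The rank in (4.1) is then polynomial, and case 1 follows from Theorem 4.1.

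In case 2, raise $t$ in steps of length at most $\Delta_0/(8Kd)$ and perform $\lceil2/\rho\rceil$ sweeps after each step. Suppose that the excess energy is at most $\Delta_0/4$ before a step. The energy and the lowest eigenvalue each change by at most $\Delta_0/8$, so the excess is then at most $\Delta_0/2$. By Theorem 4.1, the sweeps reduce it to at most $e^{-2}\Delta_0/2+\gamma/4\le\Delta_0/4$. At $t=1$ we continue as in case 1.

In case 3, apply Theorem 4.3 with $\eta=\min(1,\Delta_0/2)$ and the largest admissible $h$, choosing $k$ by (4.12). The iterate of lowest energy satisfies the assumption of case 1. ∎

## 5 Examples

We give two examples that can be checked by hand, both instances of familiar ways in which DMRG stagnates. In both, $n=2$, the unit vectors are $e_1,e_2$, and the spaces $L_i,R_i$ are not padded.

### 5.1 The energy threshold is sharp

Let $d\ge3$ and $\sigma=\operatorname{diag}(1,-1)$. Take $H_j=-\frac12\sigma\otimes\sigma$ and add $-\frac14\sigma\otimes I$ to $H_1$. The operator $H$ is diagonal. Its ground state is $e_1^{\otimes d}$, and $Y_0=e_2^{\otimes d}$ has the energy $E_1=E_0+\frac12$. Every other basis tensor has energy at least $E_0+1$.

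If the sweep starts from $Y_0$, then $\mathcal V_i$ is spanned by basis tensors that differ from $Y_0$ in at most two modes. Thus $Y_0$ is the local minimizer at each bond, and it is a fixed point for every $r$. Expanded bases change nothing, because $Y_0$ is an eigenvector. Hence the condition $E(Y^{(0)})<E_1$ cannot be relaxed to $E(Y^{(0)})\le E_1$, even for a ground state of rank one and a constant gap.

### 5.2 Longer range requires expanded bases

Let $d=3$, let $\nu=\operatorname{diag}(0,1)$, and let $\xi$ exchange $e_1$ and $e_2$. With $\nu_j$ acting on mode $j$, consider
$$
H=\tfrac14(\nu_1+\nu_2+\nu_3)+\tfrac18\,\xi\otimes I\otimes\xi,\qquad Y_0=e_1^{\otimes3}.
$$
This operator splits into $2\times2$ blocks. It has exactly one negative eigenvalue, and the others are positive. Therefore $E_0<E(Y_0)=0<E_1$.

Without expansion, the coupling term has zero compression to both two-site spaces, and $Y_0$ is a fixed point for every $r$. With expanded bases, $\mathcal V_1$ contains the ground state, which is found in the first step.

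## 6 Conclusion and perspectives

For gapped nearest-neighbour chains, two-site DMRG converges from any starting value with energy below the second eigenvalue, once the rank is large enough. For a fixed margin, both the rank and the number of sweeps are polynomial in the length of the chain. Over-approximation is what makes the argument work: the spare rank keeps the truncation loss below the gain of a sweep, and the small singular values that come with it do not enter the estimates.

The rank in (4.1) grows exponentially in $1/\gamma$, whereas the rank overhead in Theorem 4.3 is polynomial in all parameters. We do not know whether DMRG itself admits a polynomial dependence on $1/\gamma$. Some assumption on the starting value would still be needed, because finding matrix product ground states is computationally hard for inverse-polynomial gaps [19].

We have not analyzed random starting values or the infinite-system initialization of [21]. It also remains open whether the contraction factor can be made independent of $d$, as computations often suggest [20]. Extensions to tree tensor networks and to linear systems, where sweeps of the same type are used [12, 15], are natural next steps.
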